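# Frames of exponential solutions and the fundamental principle in $L^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Regularized approximation in a redundant set is accurate when the target has an expansion with small coefficients. We show that such expansions exist for every linear system of partial differential equations with constant coefficients, on every bounded convex domain. There is a discrete family of exponential solutions in which each $L^2$ solution has an expansion with square-summable coefficients, convergent in $L^2$ on compact subsets. The coefficient bound loses no derivatives and requires no enlargement of the domain. Its constant depends only on the dimension, the order and the number of unknowns. This is a Hilbert space form of the Ehrenpreis–Palamodov fundamental principle. If the domain is smooth and strongly convex and the system is not underdetermined, the family is a frame for the solution space, with bounds independent of the coefficients of the system. As a consequence, oversampled and regularized Trefftz approximation in this family reaches the accuracy of the truncation threshold.

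## 1 Introduction

A Trefftz method approximates a solution of a differential equation by other solutions of that equation. For constant coefficients the natural candidates are exponentials. They are highly redundant, so the resulting linear systems are severely ill-conditioned. Adcock and Huybrechs [1, 2] showed that this is harmless when the target can be approximated with coefficients of moderate size, and that a frame guarantees this for all targets. Their theory leaves open whether a given problem has a suitable frame.

For Trefftz methods this question has a classical ancestor. The fundamental principle of Ehrenpreis and Palamodov [11, 20] represents every solution of a constant coefficient system on a convex domain as a superposition of exponential solutions. However, its estimates lose derivatives and pass to smaller domains. Can one bound the $\ell^2$ norm of the coefficients by the $L^2$ norm of the solution? Can the exponentials form a frame? In this paper we answer the first question for all systems and all bounded convex domains, and the second for smooth strongly convex domains.

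### 1.1 Approximation with regularization

Let $\phi_1,\dots,\phi_N$ belong to a Hilbert space. Suppose that $u$ is known through its inner products with the first $M$ elements of a frame with bounds $A',B'$. Let $\mathcal P^\epsilon_{M,N}u$ be the least-squares fit to these data in the span of the $\phi_i$, computed by discarding all singular values not exceeding $\epsilon$.

**Theorem 1.1** ([2, Theorem 1.3]). *In this setting,*

$$\limsup_{M\to\infty}\|u-\mathcal P^\epsilon_{M,N}u\|\le\inf_{z\in\mathbb C^N}\Big\{\big(1+\sqrt{B'/A'}\big)\Big\|u-\sum_{i=1}^N z_i\phi_i\Big\|+\frac{\epsilon}{\sqrt{A'}}\|z\|\Big\}.$$

The limiting accuracy is therefore decided by the size of the coefficients.

### 1.2 Main results

Let $P(\zeta)$ be a matrix with $n$ columns whose entries are polynomials of degree at most $m$ on $\mathbb C^d$, where $d\ge2$ and $m\geq1$. The number of rows is arbitrary. Set

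$$\mathrm H(\Omega)=\{u\in L^2(\Omega;\mathbb C^n):P(\partial)u=0\},\qquad V=\{\zeta\in\mathbb C^d:\operatorname{rank}P(\zeta)<n\}.$$

We assume $V\neq\emptyset$, since otherwise the only solution is zero. The domain $\Omega\subset\mathbb R^d$ is open and convex, and $B_{r_0}\subset\Omega\subset B_1$, where $B_r$ is the ball of radius $r$ about the origin. Let $\mathrm H_0(\Omega)$ be the closure in $L^2(\Omega)$ of the solutions defined near $\overline\Omega$. This space contains everything that can be approximated in $L^2(\Omega)$ by exponential solutions.

An *exponential solution* is a solution of the form $\sum_k p_k(x)e^{\zeta_k\cdot x}$, with finitely many polynomials $p_k$ and *frequencies* $\zeta_k\in V$. Its *rank* is the dimension of the span of its derivatives of all orders. Rank one means a plane wave $ae^{\zeta\cdot x}$. Higher ranks are needed when $V$ has multiple or nearly coincident sheets.

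**Expansions on convex domains.** Our first result makes no assumption on the type of the system or the smoothness of the domain.

**Theorem 1.2.** *There are constants $C,c>0$, depending only on $d,n,m,r_0$, and a countable family $\Phi=\{\phi_i\}$ of exponential solutions, of rank at most $C$ and with $\|\phi_i\|_{L^2(\Omega)}\le1$, with the following properties. Here $\zeta_i$ is any frequency of $\phi_i$.*

*(a) For $T\ge1$, we have $\#\{i:|\zeta_i|\le T\}\le CT^{\dim V}$.*

*(b) For $f\in L^2(\Omega;\mathbb C^n)$, we have $\sum_i|\langle f,\phi_i\rangle|^2\le C\int_\Omega|f|^2\operatorname{dist}(x,\partial\Omega)^{-d}\,dx$.*

*(c) Let $0\le\rho\le1$. Every $u\in\mathrm H((1+\rho)\Omega)$ has an expansion $u=\sum_i z_i\phi_i$ in $L^2_{\rm loc}(\Omega)$ with*

$$\sum_i e^{c\rho|\operatorname{Re}\zeta_i|}|z_i|^2\le C\|u\|^2_{L^2((1+\rho)\Omega)}.$$

*If $\rho>0$, the series converges in $L^2(\Omega)$, and the sum of the terms with $|\operatorname{Re}\zeta_i|>T$ has norm at most $C\rho^{-d/2}e^{-c\rho T}\|u\|_{L^2((1+\rho)\Omega)}$.*

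*(d) For $u\in\mathrm H_0(\Omega)$, we have $c\|u\|^2\le\sum_i|\langle u,\phi_i\rangle|^2$.*

The case $\rho=0$ of (c) is the fundamental principle without loss. Parts (a) and (b) show that the small coefficients are not obtained by repeating functions many times. By John's theorem, any bounded convex domain has an affine image with $r_0=1/d$. The class of systems is affinely invariant, so the constants in (d) and in the case $\rho=0$ of (c) can be taken to depend on $d,n,m$ alone.

**Frames on strongly convex domains.** Curvature removes the weight in (b).

**Theorem 1.3.** *Suppose that $\partial\Omega$ is $C^3$ with positive principal curvatures, and that $V\ne\mathbb C^d$. Then $\mathrm H_0(\Omega)=\mathrm H(\Omega)$, and $\Phi$ is a frame for this space:*

$$A\|u\|^2\le\sum_i|\langle u,\phi_i\rangle|^2\le B\|u\|^2,\qquad u\in\mathrm H(\Omega).$$

*The bounds $A,B>0$ depend only on $\Omega$, $n$ and $m$.*

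This covers the heat, wave, Schrödinger, Maxwell, Stokes and elasticity equations. The frame bounds do not depend on frequencies or material parameters, even when these degenerate.

**Corollary 1.4.** *Enumerate $\Phi$ in any order, and sample with a frame for $L^2(\Omega;\mathbb C^n)$ as in §1.1. With $C$ depending only on $d,n,m,r_0$,*

$$\limsup_{N\to\infty}\limsup_{M\to\infty}\|u-\mathcal P^\epsilon_{M,N}u\|\le\frac{C\epsilon}{\sqrt{A'}}\|u\|,\qquad u\in\mathrm H_0(\Omega).$$

Dilation shows that $\mathrm H_0(\Omega)=\mathrm H(\Omega)$ also holds whenever each equation is homogeneous. We do not prove this equality in general. Our constants come partly from a compactness argument and are not explicit.

### 1.3 Relation to other work

Parolin, Huybrechs and Moiola [21] proved that evanescent plane waves form a continuous frame for the $H^1$ solutions of the Helmholtz equation in a disc. Galante, Moiola and Parolin [12] treated the ball. Both papers separate variables, and both leave the stability of their discrete sets unproved.

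For the Cauchy–Riemann equations there is a long history, beginning with Leont'ev's exponential series [17]. Exact Hilbert space descriptions by Laplace transforms are due to Isaev and Yulmukhametov [16] for planar convex domains, and to Lindholm [18] and Chatterjee [7] for strongly convex domains in several variables. We know of no earlier result without loss for general systems, or for a general scalar equation.

The proof uses several known ideas. The logarithmic Laplace transform of $\Omega$ and its Hessian metric appear in [3, 6]. The perturbation argument of §3.1 is modelled on Douady's privileged polydiscs [9], and the complex of §3.2 is a dual form of Spencer's [22]. The formula in §4 is related to the explicit fundamental principle of Berndtsson and Passare [4]. The upper frame bound relies on the fractal restriction estimate of Du and Zhang [10].

The main point is to carry out the local algebra in the Hessian metric, with constants independent of the system. In each unit ball of this metric, exponentials live on a single cap of $\Omega$, and no derivatives are lost when the balls are summed.

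## 2 Preliminaries

We write $\zeta=\eta+i\xi$, and the dot product is bilinear. Implied constants depend on $d,n,m,r_0$ and on any radii fixed in the statement at hand. Polynomials carry the Euclidean norm of their coefficients.

### 2.1 A metric on frequency space

Let $h(\eta)=\sup_{x\in\Omega}\eta\cdot x$ and $\Psi(\eta)=\log\int_\Omega e^{2\eta\cdot x}dx$. Denote by $b_\eta$ and $S_\eta^2$ the mean and covariance of the probability density $e^{2\eta\cdot x-\Psi(\eta)}$ on $\Omega$, with $S_\eta$ positive definite. Thus $\Psi$ has gradient $2b_\eta$ and Hessian $4S_\eta^2$.

**Lemma 2.1.** *There is $R\in(0,1)$, depending only on $d$ and $r_0$, such that the following hold.*

*(i) We have $e^{\Psi(\eta)}\asymp e^{2h(\eta)}\det S_\eta$ and $|S_\eta\eta|\lesssim1$. Also $\|S_\eta\|\le1$ and $10R\|S_\eta^{-1}\|\le1+|\eta|$.*

*(ii) If $|S_\eta(\eta'-\eta)|\le5R$, then $S_{\eta'}^2\asymp S_\eta^2$ and $h(\eta')=\eta'\cdot b_\eta+O(1)$.*

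*(iii) The map $\eta\mapsto b_\eta$ is a diffeomorphism from $\mathbb R^d$ onto $\Omega$. The map $w\mapsto S_\eta^{-1}(b_{\eta+S_\eta^{-1}w}-b_\eta)$ on $B_{5R}$, and its inverse, have bounded derivatives of each order.*

*Proof.* In the variable $y=S_\eta^{-1}(x-b_\eta)$, the density becomes an isotropic log-concave density $p$. Hence $p\lesssim1$, and $p\asymp1$ on $B_{1/9}$ [19, Theorem 5.14]. If $p(y)\ge p(0)/e$, then $p\gtrsim1$ on the convex hull of $y$ and $B_{1/9}$, which forces $|y|\lesssim1$. Log-concavity now gives $p(y)\lesssim e^{-c|y|}$.

The relations $\sup p\asymp1\asymp p(0)$ give the first claim in (i), and $h(\eta)=\eta\cdot b_\eta+O(1)$. Since $p(y)=p(0)e^{2S_\eta\eta\cdot y}$ on $B_{1/9}$, we get $|S_\eta\eta|\lesssim1$. The decay of $p$ also gives

$$\{x\in\Omega:h(\eta)-\eta\cdot x\le2\}\subset b_\eta+S_\eta B_C.\tag{2.1}$$

Let $x_0\in\overline\Omega$ maximize $\eta\cdot x$, and put $t=1/(1+|\eta|)$. The cap in (2.1) contains $(1-t)x_0+tB_{r_0}$, so $\|S_\eta^{-1}\|\lesssim1+|\eta|$. Finally, $\Omega\subset B_1$ gives $\|S_\eta\|\le1$.

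For $w=S_\eta(\eta'-\eta)$, the density belonging to $\eta'$ is $e^{2w\cdot y}p(y)/Z(w)$. The bounds on $p$ show that, on a fixed small ball, $\log Z$ has bounded derivatives of each order and Hessian comparable to the identity. This proves the local claim in (iii). It also proves (ii), on applying (i) to

$$\Psi(\eta')=\Psi(\eta)+2(\eta'-\eta)\cdot b_\eta+\log Z(w).$$

For $x\in\Omega$, the function $\Psi(\eta)-2\eta\cdot x$ is strictly convex and coercive. So $b_\eta=x$ has exactly one solution. ∎

### 2.2 Cells and quotient norms

Put $B(\zeta,s)=\{\zeta+S_\eta^{-1}w:w\in\mathbb C^d,\ |w|<s\}$. Let $r\le R/2$ be a small constant, to be fixed in §4.1. Choose a maximal family of disjoint balls $B(\zeta_\nu,cr)$. By Lemma 2.1(ii), the balls $B(\zeta_\nu,r/2)$ cover $\mathbb C^d$ if $c$ is small. Comparison of volumes shows that each *cell* $B(\zeta_\nu,4R)$ meets boundedly many others. On a cell, $1+|\eta|$ and $1+|\zeta|$ vary by bounded factors.

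We write $S_\nu,b_\nu$ for the values at $\operatorname{Re}\zeta_\nu$, and use the local coordinate $w=S_\nu(\zeta-\zeta_\nu)$. Fix a partition of unity $\chi_\nu\in C_c^\infty(B(\zeta_\nu,r))$ with bounded $w$-derivatives of each order.

Let $\mathcal M\subset\mathbb C[\zeta]^n$ be a submodule. For a holomorphic $\mathbb C^n$-valued function on an open set $U$, write $F\equiv0$ modulo $\mathcal M$ if every germ of $F$ is a combination of elements of $\mathcal M$ with holomorphic coefficients. For bounded $F$, define

$$q_{\mathcal M}(F,U)=\min\Big\{\sup_U|G|:G\equiv F\text{ on }U\Big\}.$$

The minimum exists by Montel's theorem and the closedness of submodules of germs.

In global statements, $\mathcal M$ is the module generated by the rows of $P$, and $\mathcal M_\nu$ is the same module written in the coordinate $w$. Both are generated in degree at most $m$. For a parameter $\sigma\in[1/2,2]$, let

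$$g_\nu(\zeta)=(\det S_\nu)^{1/2}e^{\sigma\zeta\cdot b_\nu}.$$

On $B(\zeta_\nu,5R)$ we have $|g_\nu|\asymp(\det S_\eta)^{1/2}e^{\sigma h(\eta)}$. For entire $F$, let $F_\nu$ be $F/g_\nu$ written in the coordinate $w$, and set

$$q_\nu=q_{\mathcal M_\nu}(F_\nu,B_R),\qquad s_\nu=\sup_{B_{3R}}|F_\nu|.$$

We apply this to Laplace transforms $F(\zeta)=\int f(x)e^{\zeta\cdot x}dx$. Let $\sigma=1$ and $t_\nu\ge0$, and let $t(\zeta)$ be the largest $t_\nu$ among the cells containing $\zeta$. The mean value inequality and Plancherel's theorem give

$$\sum_\nu t_\nu s_\nu^2\lesssim\iint t(\zeta)|F(\zeta)|^2e^{-2h(\eta)}\det S_\eta\,d\xi\,d\eta,\qquad\int|F(\zeta)|^2d\xi=(2\pi)^d\int|f|^2e^{2\eta\cdot x}dx.\tag{2.2}$$

## 3 Uniform division

The modules $\mathcal M_\nu$ can degenerate as $\nu$ varies. We therefore need local estimates that hold uniformly for all submodules $\mathcal M\subset\mathbb C[w]^n$ generated in degree at most $m$. Write $\mathcal M_{\le D}$ for the elements of degree at most $D$.

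### 3.1 Division with bounds

**Lemma 3.1.** *Given $d,n,m$ and $r_2>0$, there are $r_1\in(0,r_2)$, $D$ and $C$ such that the following hold for every such $\mathcal M$ and all bounded holomorphic $F$ on $B_{r_2}$.*

*(i) If $F\equiv0$, then $F=\sum_k a_kp_k$ on $B_{r_1}$, where $\{p_k\}$ is an orthonormal basis of $\mathcal M_{\le D}$ and $a=(a_k)$ is holomorphic with $|a|\le C\sup|F|$.*

*(ii) Let $U$ be a proper subspace of the linear forms. There are a linear form $\ell\notin U$ and a univariate polynomial $p\ne0$ of degree at most $D$, both independent of $F$, such that for every $L\in\mathbb N$ the module $\mathcal M'=\mathcal M+\ell^Lp(\ell)\mathbb C[w]^n$ satisfies*

$$q_{\mathcal M}(F,B_{r_1})\le Cq_{\mathcal M'}(F,B_{r_2})+C2^{-L}q_{\mathcal M}(F,B_{r_2}).$$

We use the Grauert–Hironaka division theorem in the following form; see [13]. Give the monomial $w^\alpha e_k$ the weight $\lambda\cdot\alpha+\mu_k$, where the numbers $\lambda_j,\mu_k$ are positive and rationally independent. The initial monomial of a series is its monomial of least weight. Let $\mathcal O$ be the ring of germs at $0$, let $K=G\mathcal O^q\subset\mathcal O^n$, and let $E$ be the set of monomials that are not initial for any element of $K$. Let $\mathcal A$ be the Banach algebra of series with $\sum|a_\alpha|t^{\lambda\cdot\alpha}<\infty$. Then, for all small $t>0$,

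$$\mathcal O^n=K\oplus\mathcal O(E),\qquad\mathcal A^n=G\mathcal A^q\oplus\mathcal A(E),\tag{3.1}$$

where $(E)$ indicates series supported on $E$.

*Proof of Lemma 3.1.* If the lemma is false, there are pairs $(\mathcal M_j,U_j)$ for which it fails with $r_1=1/j$ and $D=C=j$. It suffices to prove it with fixed constants along a subsequence.

*Step 1: a limit.* Passing to a subsequence, assume that $U_j\to U$ and $(\mathcal M_j)_{\le e}\to L_e$ in the relevant Grassmannians, for every $e$. Then $L_e\subset L_{e+1}$ and $w_kL_e\subset L_{e+1}$. After homogenization, $\bigoplus_eL_e$ is a graded submodule of $\mathbb C[w_0,w]^n$, and hence is finitely generated. So there is $D\ge m$ with

$$L_{D+e}=\mathbb C[w]_{\le e}\,L_D\qquad\text{for all }e\geq0.$$

Let the $q$ columns of $G_j$ be an orthonormal basis of $(\mathcal M_j)_{\le D}$, and assume $G_j\to G$. Multiplication by $G_j$ maps $\mathbb C[w]^q_{\le e}$ into $(\mathcal M_j)_{\le D+e}$. The limit map has rank $\dim L_{D+e}$, so for large $j$ the ranks agree, and the kernels converge. Consequently, if the columns of $Q$ generate the polynomial relations of $G$, there are polynomial matrices $Q_j\to Q$ of bounded degree with $G_jQ_j=0$.

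*Step 2: division for the limit.* Let $K=G\mathcal O^q$. Choose unitary coordinates so that $w_1\notin U$ and $w_1$ lies in no nonmaximal associated prime of $\mathcal O^n/K$. Put

$$K'=\{F\in\mathcal O^n:w_1^kF\in K\text{ for some }k\}.$$

Then $K'/K$ is finite-dimensional. By (3.1), the corresponding monomial sets satisfy $E'\subset E$ and $\#(E\setminus E')<\infty$.

If $\lambda_1$ is large, then $w_1E'\subset E'$. To see this, choose finitely many elements of $K'$ whose restrictions to $w_1=0$ have initial monomials generating those of $K'|_{w_1=0}$. For large $\lambda_1$, these elements have the same initial monomials as their restrictions. Let $E''\supset E'$ consist of the monomials divisible by none of these. An element of $K'$ supported on $E''$ vanishes on $w_1=0$, and its quotient by $w_1$ is again such an element. It is therefore zero. By (3.1), $E'=E''$, which proves the claim.

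By flatness, $Q$ also generates the relations of $G$ over $\mathcal O$. Apply (3.1) to both $G$ and $Q$. For small $t$ we obtain the exact sequence

$$\mathcal A^{q'}\longrightarrow\mathcal A^q\oplus\mathcal A(E)\longrightarrow\mathcal A^n\longrightarrow0,$$

with maps $b\mapsto(Qb,0)$ and $(a,v)\mapsto Ga+v$. We take $t$ so small that the polydisc $\Delta$ with radii $t^{\lambda_k}$ satisfies $2\overline\Delta\subset B_{r_2}$. Then $\|F\|_{\mathcal A}\le C\sup_{B_{r_2}}|F|$.

*Step 3: perturbation.* Replace $G,Q$ by $G_j,Q_j$. For large $j$, the second map remains surjective, with uniformly bounded preimages. The sequence also remains exact. Indeed, the open mapping theorem shows that any $y$ in the new kernel differs from an element of the new image by at most $\|y\|/2$. The difference again lies in the kernel, and we iterate.

Thus $\mathcal A^n=G_j\mathcal A^q\oplus\mathcal A(E)$, and the projections $\pi_j$ onto $\mathcal A(E)$ are uniformly bounded. If $F\equiv0$ modulo $\mathcal M_j$, Cartan's Theorem B gives $F\in G_j\mathcal A^q$. Any preimage $(a,v)$ of $F$ then has $v=0$. This proves (i).

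The image of $\mathcal A(E')$ in $\mathcal A^n/G_j\mathcal A^q$ is invariant under $w_1$ and has codimension $\#(E\setminus E')$. Let $p$ be the characteristic polynomial of $w_1$ on the quotient by this image, and take $\ell=w_1$. Then

$$\pi_j\big(w_1^Lp(w_1)\mathcal A^n\big)\subset\mathcal A(w_1^LE').$$

By Theorem B again, the part of $\pi_jF$ supported outside $w_1^LE'$ depends only on $F$ modulo $\mathcal M'$. Its norm is therefore at most $Cq_{\mathcal M'}(F,B_{r_2})$. The remaining part is divisible by $w_1^L$, so on $\Delta/2$ it is at most $C2^{-L}q_{\mathcal M_j}(F,B_{r_2})$. Choosing $B_{r_1}\subset\Delta/2$ and increasing $D$ proves (ii). ∎

### 3.2 A Koszul complex

Consider forms $a=\sum_Ia_I(w,z)\,dx_I$ whose coefficients are $\mathbb C^n$-valued and polynomial in an auxiliary variable $z\in\mathbb C^d$. Write $a\approx0$ if $a_I(w,\cdot)\in\mathcal M$ for all $I$ and $w$. Define

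$$\kappa a=\sum_k(z_k-w_k)\,dx_k\wedge a.$$

**Lemma 3.2.** *Given $d,n,m,e$ and $r_2$, there are $e',r_1,C$ with the following property. Let $a$ be a $k$-form, holomorphic in $w\in B_{r_2}$ and of degree at most $e$ in $z$. Suppose that $k<d$ and $\kappa a\approx0$, or that $k=d$ and $a(w,w)\equiv0$. Then $a\approx\kappa a'$ on $B_{r_1}$, where $a'$ is holomorphic, has degree at most $e'$ in $z$, and satisfies $\sup|a'|\le C\sup|a|$. For $k=0$ the conclusion is $a\approx0$.*

*Proof.* First let $a$ be polynomial in $w$, and use the variables $v=z-w$ and $z$. Let $\iota=\sum_j\partial_{v_j}\iota_j$, where $\iota_j$ is contraction with $\partial/\partial x_j$. On $k$-forms homogeneous of degree $s$ in $v$, we have $\kappa\iota+\iota\kappa=s+d-k$. Dividing $\iota$ by this number, where it is nonzero, gives a $\mathbb C[z]$-linear map $\mathcal H$ independent of $\mathcal M$. The difference $a-\kappa\mathcal Ha$ equals $\mathcal H\kappa a$ if $k<d$, and $a(z,z)$ if $k=d$. In both cases $a\approx\kappa\mathcal Ha$.

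The polynomial forms satisfying the hypothesis make up a submodule $\mathcal Z$ of a free $\mathbb C[w]$-module of bounded rank. It is the kernel, or a coordinate projection of the kernel, of a polynomial matrix of bounded size and degree. By Hermann's theorem [14], such a kernel is generated in a degree bounded independently of the matrix entries.

By flatness, a holomorphic form satisfying the hypothesis is zero modulo $\mathcal Z$. Lemma 3.1(i) writes it as $\sum_ja_j(w)p_j(w,z)$, with bounded $a_j$ and with $p_j\in\mathcal Z$ of unit norm and bounded degree. Take $a'=\sum_ja_j\mathcal Hp_j$. ∎

## 4 An estimate without loss

In this section we bound the pairing of a solution with a test function by the local quotient norms $q_\nu$.

### 4.1 Construction of a small form

We now use forms in $dx$ and $d\bar\zeta$, with $\kappa=(z-\zeta)\cdot dx\,\wedge$ and $\nabla=\bar\partial_\zeta+\kappa$. In $F\,dx$, the symbol $dx$ stands for $dx_1\wedge\dots\wedge dx_d$. The substitution

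$$\zeta=\zeta_\nu+S_\nu^{-1}w,\qquad z=\zeta_\nu+S_\nu^{-1}z',\qquad x=S_\nu y$$

preserves the expression for $\kappa$ and turns $\mathcal M$ into $\mathcal M_\nu$. The *normalized coefficients* of a form are its coefficients in these variables, divided by $g_\nu\det S_\nu$. For bounded degree in $z$, passing to a neighbouring cell changes their size by a bounded factor.

**Proposition 4.1.** *The radius $r$ can be chosen so that, for every entire $F$, there are smooth forms $G$ and $\Gamma$, of degrees $d$ and $d-1$ and of bounded degree in $z$, with*

$$F\,dx\approx G+\nabla\Gamma.$$

*At each $\zeta$, the normalized coefficients of $G$ and their $w$-derivatives of each order are $O(\max q_\nu)$. Those of $\Gamma$ are $O(\max s_\nu)$. The maxima are over the indices with $\zeta\in B(\zeta_\nu,r)$.*

*Proof.* We use Čech cochains indexed by tuples $(\nu_0,\dots,\nu_p)$ whose balls $B(\zeta_{\nu_k},r)$ have a common point. Let $\delta$ be the coboundary. Let $\kappa$ act on $p$-cochains with the additional sign $(-1)^p$, so that it anticommutes with $\delta$. We construct holomorphic $p$-cochains $c^p$ and $\gamma^p$, with values in forms of degrees $d-p$ and $d-p-1$, such that

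$$c^0\approx F\,dx-\kappa\gamma^0,\qquad c^p\approx-\delta\gamma^{p-1}-\kappa\gamma^p\quad(1\le p\le d),\qquad\gamma^d=0.\tag{4.1}$$

Their normalized sizes will be $O(\max_kq_{\nu_k})$ and $O(\max_ks_{\nu_k})$, respectively.

Let $c^0_\nu$ be $dx$ times a representative of $F$ that attains $q_\nu$. Lemma 3.2 supplies $\gamma^0$. Suppose (4.1) holds up to level $p-1$. Then $\delta c^{p-1}\approx\kappa\delta\gamma^{p-1}$, so $\delta c^{p-1}$ satisfies the hypothesis of Lemma 3.2. We obtain $c^p$ of the required size with $\kappa c^p\approx-\delta c^{p-1}$. Now $\kappa(c^p+\delta\gamma^{p-1})\approx0$, and a second application supplies $\gamma^p$.

Each application is made in the coordinates of $\nu_0$ and shrinks the radius by a fixed factor. There are at most $2d+1$ applications. We choose $r$ much smaller than the last radius. Then all coboundaries are defined where they are used, and Cauchy's estimates bound all derivatives on the supports of the $\chi_\nu$.

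Define

$$\mathcal Jc=\sum_{\nu_0,\dots,\nu_p}\chi_{\nu_0}\,\bar\partial\chi_{\nu_1}\wedge\dots\wedge\bar\partial\chi_{\nu_p}\wedge c_{\nu_0\dots\nu_p}.$$

Since $\sum\chi_\nu=1$, we have $\mathcal J(\delta+\kappa)=\nabla\mathcal J$ on holomorphic cochains. Take $G=\sum_p\mathcal Jc^p$ and $\Gamma=\sum_p\mathcal J\gamma^p$. ∎

### 4.2 The duality estimate

**Proposition 4.2.** *Let $u$ be a smooth solution near the closure of $\sigma\Omega$. Let $F$ be the Laplace transform of $f\in C_c^\infty(\sigma\Omega;\mathbb C^n)$. Then*

$$\Big|\int u\cdot f\Big|^2\lesssim\|u\|^2_{L^2(\sigma\Omega)}\sum_\nu q_\nu^2.$$

*Proof.* To a form $a$ associate the scalar form

$$[a]=e^{-\zeta\cdot x}\,\big(a(\zeta,\partial_x)\cdot u\big)(x)\wedge d\zeta_1\wedge\dots\wedge d\zeta_d.$$

Then $d[a]=[\nabla a]$. Since $u$ is a solution, $a\approx0$ implies $[a]=0$. We integrate over

$$\Sigma=\{(x,\zeta):x=\sigma b_\eta\}.$$

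By Lemma 2.1(iii), $(x,\xi)\in\sigma\Omega\times\mathbb R^d$ are coordinates on $\Sigma$. Fourier inversion gives $\int_\Sigma[F\,dx]=(2\pi i)^d\int u\cdot f$.

The numbers $s_\nu$ decay faster than any power of $|\zeta_\nu|$. On $\Sigma$, the product $e^{-\zeta\cdot x}g_\nu$ is bounded on the cell, and all other factors grow at most polynomially. Stokes' theorem therefore applies to $[\Gamma]$ with no boundary term, and

$$(2\pi i)^d\int u\cdot f=\int_\Sigma[G].\tag{4.2}$$

As in §2.2, take a partition of unity $\theta_j(\eta)$ subordinate to boundedly overlapping sets $U_j=\{|S_j(\eta-\eta_j)|<R\}$, where $S_j=S_{\eta_j}$. Write $\nu\sim j$ if $B(\zeta_\nu,r)$ meets $U_j+i\mathbb R^d$. Each $\nu$ is related to boundedly many $j$. On the $j$th piece of $\Sigma$, use the coordinates

$$y=S_j^{-1}(x-\sigma b_{\eta_j}),\qquad\omega=S_j\xi.$$

Here $y$ stays in a bounded set, and $S_j\eta$ is bounded together with its $y$-derivatives. For $\nu\sim j$,

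$$e^{-\zeta\cdot x}g_\nu=(\det S_\nu)^{1/2}\,e^{-i\omega\cdot y}\,e^{-\eta\cdot(x-\sigma b_\nu)}\,e^{i\sigma\xi\cdot(b_\nu-b_{\eta_j})}.$$

The third factor is bounded together with its $y$-derivatives. The fourth has modulus one and does not depend on $y$. The factor $\det S_\nu$ in the normalization of $G$ cancels the Jacobian of $d\zeta_1\wedge\dots\wedge d\zeta_d$.

Expand $G$ in powers of $S_j(z-i\xi)$. The $j$th piece of (4.2) is then a sum of boundedly many terms

$$(\det S_j)^{1/2}\iint A_\alpha(y,\omega)\cdot\partial_y^\alpha\big(e^{-i\omega\cdot y}u\big)\,dy\,d\omega.$$

Each $A_\alpha$ has compact support in $y$ and satisfies $|\partial_y^\beta A_\alpha|\lesssim_\beta a_j(\omega)$. Here $a_j(\omega)$ is the largest $q_\nu$ for which $B(\zeta_\nu,r)$ meets $U_j+i\xi$. In particular, $\|a_j\|^2_{L^2}\lesssim\sum_{\nu\sim j}q_\nu^2$.

Integrate by parts in $y$. Expand $\partial_y^\alpha A_\alpha$ in a Fourier series in $y$ on a fixed cube. Its $k$th coefficient is $O((1+|k|)^{-d-1}a_j(\omega))$, so Plancherel's theorem, applied term by term, gives

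$$\Big\|\int\partial_y^\alpha A_\alpha(y,\omega)e^{-i\omega\cdot y}d\omega\Big\|_{L^2(dy)}\lesssim\|a_j\|_{L^2}.$$

Since $dx=\det S_j\,dy$, the $j$th piece is $O(\|u\|_{L^2(\sigma b(U_j))}\|a_j\|_{L^2})$. The sets $\sigma b(U_j)$ overlap boundedly because $b$ is injective. The Cauchy–Schwarz inequality in $j$ completes the proof. ∎

## 5 Discretization

It remains to replace each $q_\nu$ by boundedly many linear functionals.

### 5.1 Reduction to finite codimension

The next two lemmas are uniform over modules generated in degree at most $m$.

**Lemma 5.1.** *Given $r_1<r_2$ and $s>0$, there is a finite set $X\subset B_{r_2}$ such that every bounded holomorphic $F$ on $B_{r_2+s}$ satisfies*

$$q_{\mathcal M}(F,B_{r_1})\lesssim\max_{w\in X}q_{\mathcal M}(F,w+B_s).$$

*Proof.* Let $X$ be a sufficiently fine net, and call the maximum $q$. The construction of Proposition 4.1 is local. Carry it out with $S_\nu=I$, $g_\nu=1$, centres in $X$, and $s$ in place of $R$. On $B_{r_2}$ it gives $F\,dx\approx G+\nabla\Gamma$ with $G=O(q)$. In particular, $\nabla G\approx0$.

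Let $G^p$ be the component of $G$ of highest degree $p$ in $d\bar w$. Then $\bar\partial G^p\approx0$. After projecting its coefficients onto the orthogonal complement of $\mathcal M$ among polynomials of bounded degree, we have $\bar\partial G^p=0$. If $p\ge1$, solve $\bar\partial K=G^p$ on $B_{r_2}$ with $K$ smooth and $\|K\|_{L^2}\lesssim q$ [15, Chapter IV]. Replacing $G$ by $G-\nabla K$ lowers $p$.

After at most $d$ steps, $G=G_0(w,z)\,dx$ is holomorphic, with $L^2$ norm $O(q)$. Take the coefficient of $dx$ in $F\,dx\approx G+\nabla\Gamma$ and put $z=w$. This shows that $F(w)-G_0(w,w)$ is a combination of elements of $\mathcal M$ with smooth coefficients. Its Taylor series at each point therefore lies in the formal module generated by $\mathcal M$. Faithful flatness of formal over convergent series gives $F\equiv G_0(w,w)$. The latter function is $O(q)$ on $B_{r_1}$. ∎

**Lemma 5.2.** *Given $r_1<r_2$ and $\vartheta>0$, there is $C$ with the following property. For each $\mathcal M$ there are at most $C$ modules $\mathcal M'\supset\mathcal M$, with $\dim_{\mathbb C}\mathbb C[w]^n/\mathcal M'\le C$, such that all bounded holomorphic $F$ on $B_{r_2}$ satisfy*

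$$q_{\mathcal M}(F,B_{r_1})\le C\max_{\mathcal M'}q_{\mathcal M'}(F,B_{r_2})+\vartheta\,q_{\mathcal M}(F,B_{r_2}).$$

*Proof.* Say that $\mathcal M$ has level $k$ if it contains $p_j(\ell_j)\mathbb C[w]^n$ for $k$ independent linear forms $\ell_j$ and nonzero polynomials $p_j$ of degree at most $m$. Every module has level $0$. We use descending induction on $k$, for all $m,r_1,r_2,\vartheta$ at once. At level $d$ the codimension is at most $nm^d$, and we take $\mathcal M'=\mathcal M$.

Let $k<d$ and $t=(r_2-r_1)/3$. Let $s$ be the inner radius that Lemma 3.1 gives for the outer radius $t$. Apply Lemma 5.1 with $X\subset B_{r_1+t}$. Then apply Lemma 3.1(ii) at each $w\in X$, with $U$ the span of the $\ell_j$. This gives

$$q_{\mathcal M}(F,B_{r_1})\le C_1\max_{w\in X}q_{\mathcal M_w}(F,B_{r_1+2t})+C_12^{-L}q_{\mathcal M}(F,B_{r_2}),$$

with $C_1$ independent of $L$. Fix $L$ so that $C_12^{-L}\le\vartheta/2$. Each $\mathcal M_w\supset\mathcal M$ has level $k+1$ for a larger, bounded value of $m$. Apply the induction hypothesis to it with tolerance $\vartheta/(2C_1)$, and use $q_{\mathcal M_w}\le q_{\mathcal M}$. ∎

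### 5.2 Construction of the family

For a small fixed $s$, each ball $w+B_s$ with $w\in B_{4R}$, in the coordinates of $\nu$, lies inside $B(\zeta_\mu,R)$ for a neighbouring cell $\mu$. Lemma 5.1 therefore gives

$$q_{\mathcal M_\nu}(F_\nu,B_{3R})\le C_2\max_\mu q_\mu,$$

with the maximum over neighbouring cells. Apply Lemma 5.2 to each $\mathcal M_\nu$ with radii $R$ and $3R$. Square, sum over $\nu$, and fix $\vartheta$ small enough to absorb the last term. Whenever $\sum q_\nu^2<\infty$, we obtain

$$\sum_\nu q_\nu^2\lesssim\sum_\nu\sum_{\mathcal M'}q_{\mathcal M'}(F_\nu,B_{3R})^2.\tag{5.1}$$

The modules $\mathcal M'$ depend on $\nu$, but not on $F$ or $\sigma$.

The bounded holomorphic functions on $B_{3R}$ modulo $\mathcal M'$ form a space of bounded dimension, normed by $q_{\mathcal M'}$. Its dual consists of combinations of derivatives at finitely many points, which correspond to points of $V$ in the cell. By Auerbach's lemma, there are boundedly many functionals $\lambda$ of norm one with $q_{\mathcal M'}\lesssim\max|\lambda|$. For each of them, define $\phi$ by

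$$\int f\cdot\phi=\lambda(F_\nu),\qquad\text{with }\sigma=1.$$

Then $\phi$ is an exponential solution with frequencies in the cell. Its derivatives correspond to functionals in the same dual space, so its rank is bounded. Moreover,

$$\Big|\int f\cdot\phi\Big|\le s_\nu\lesssim\|f\|_{L^2(\Omega)}\tag{5.2}$$

by Lemma 2.1(i). We let $\Phi$ consist of all these functions, multiplied by a constant that makes their norms at most one. Only cells for which $B(\zeta_\nu,3R)$ meets $V$ contribute. We call these cells *active*.

### 5.3 Proofs of Theorem 1.2 and Corollary 1.4

*Proof of (a).* Regard $\Psi$ as a plurisubharmonic function of $\zeta$. On each cell, $dd^c\Psi\asymp dd^c|w|^2$. Let $Y$ be a component of $V$, of dimension $k$, that meets $B(\zeta_\nu,3R)$. Lelong's lower bound for the volume of an analytic set gives

$$\int_{Y\cap B(\zeta_\nu,4R)}(dd^c\Psi)^k\gtrsim1.$$

On the other hand, $|\Psi(T\eta)-\Psi(0)|/T\le2|\eta|$. Apply the Chern–Levine–Nirenberg inequality [8, Chapter III] to this rescaled function and to $Y/T$, whose volume in a fixed ball is $O(\deg Y)$. It gives

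$$\int_{Y\cap\{|\zeta|\le T\}}(dd^c\Psi)^k\lesssim T^k\deg Y.$$

The set $V$ is defined by minors of degree at most $nm$, so Bézout's inequality gives $\sum_Y\deg Y\le(nm)^d$. Bounded overlap of the cells now proves (a).

*Proof of (b).* Use (5.2) and (2.2) with $t_\nu=1$, together with $\det S_\eta\le1$ and $h(\eta)-\eta\cdot x\ge|\eta|\operatorname{dist}(x,\partial\Omega)$.

*Proof of (c).* Changing the parameter from $1$ to $\sigma$ multiplies $F_\nu$ by a holomorphic function of modulus comparable to $e^{(1-\sigma)h(\eta)}$. Let $t_i(\sigma)$ be the supremum of $e^{2(1-\sigma)h}$ over the cell of $\phi_i$. Proposition 4.2 and (5.1) give

$$\Big|\int u\cdot f\Big|^2\lesssim\|u\|^2_{L^2(\sigma\Omega)}\sum_it_i(\sigma)\Big|\int f\cdot\phi_i\Big|^2.\tag{5.3}$$

Now let $\sigma=1+\rho$, $u\in\mathrm H(\sigma\Omega)$ and $f\in C_c^\infty(\Omega)$. Apply (5.3) to mollifications of $u$, with a parameter $\sigma'<\sigma$. Remove the mollification and let $\sigma'\uparrow\sigma$. Dominated convergence applies, because $\int f\cdot\phi_i$ decays exponentially in $|\operatorname{Re}\zeta_i|$ and rapidly in $|\zeta_i|$. Hence (5.3) holds for these $u$ and $f$.

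Since $h(\eta)\ge r_0|\eta|$, we have $t_i(\sigma)\lesssim e^{-c\rho|\operatorname{Re}\zeta_i|}$. Apply the Riesz representation theorem to the functional $(\int f\cdot\phi_i)_i\mapsto\int u\cdot f$. It gives coefficients $z_i$ with the stated bound, for which $u=\sum z_i\phi_i$ as distributions on $\Omega$. By (b) and duality, the series converges in $L^2_{\rm loc}(\Omega)$.

For $\rho>0$, (2.2) and (5.2) give

$$\sum_{|\operatorname{Re}\zeta_i|\ge T}e^{-c\rho|\operatorname{Re}\zeta_i|}|\langle f,\phi_i\rangle|^2\lesssim\rho^{-d}e^{-c'\rho T}\|f\|^2_{L^2(\Omega)},\qquad T\ge0.$$

Duality yields convergence in $L^2(\Omega)$ and, after decreasing $c$, the tail bound.

*Proof of (d) and Corollary 1.4.* Let $u\in\mathrm H_0(\Omega)$ be nonzero. It can be approximated arbitrarily well by solutions $v$ with $\|v\|_{L^2((1+\rho)\Omega)}\le2\|u\|$, where $\rho>0$ depends on $v$. By (c), $u$ is then a limit in $L^2(\Omega)$ of finite sums $\sum z_i\phi_i$ with $\|z\|\lesssim\|u\|$. Pairing these sums with $u$ proves (d). Inserting them into Theorem 1.1 proves the corollary. ∎

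## 6 The upper frame bound

On a strongly convex domain, (2.2) gives an upper frame bound for each dyadic range of $|\eta|$. To add up the ranges, we show that solutions from one range cannot concentrate in a much thinner boundary layer.

### 6.1 An uncertainty principle

We use the following theorem of Du and Zhang [10, Corollary 1.7]. Let $1\le\alpha\le d$. Let $Y$ be a union of lattice unit cubes in a ball of radius $T\ge1$ in $\mathbb R^d$, such that each ball of radius $s\ge1$ contains at most $Ks^\alpha$ of the cubes. Then, for every $\varepsilon>0$,

$$\Big\|\int_{|y'|\le1}a(y')e^{i\xi\cdot(y',|y'|^2)}dy'\Big\|_{L^2(Y)}\le C_{d,K,\varepsilon}T^{\alpha/(2d)+\varepsilon}\|a\|_{L^2}.\tag{6.1}$$

Let $\Pi_\vartheta=\{y\in\mathbb R^d:|y'|\le1/2,\ |y_d-|y'|^2|\le\vartheta\}$.

**Lemma 6.1.** *Let $Q\ne0$ be a polynomial of degree at most $D$ on $\mathbb C^d$, and let $X=\{\xi\in\mathbb R^d:\operatorname{dist}(i\xi,Q^{-1}(0))\le K\}$. If $v\in L^2(\mathbb R^d)$ has spectrum in $X$, then*

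$$\|v\|_{L^2(\Pi_\vartheta)}\le C\vartheta^\gamma\|v\|_{L^2(\mathbb R^d)},$$

*where $C,\gamma>0$ depend only on $d,D,K$.*

*Proof.* Take a real ball of radius $s\ge1$, and normalize the supremum of $|Q(i\xi)|$ on it to be one. On a fixed complex dilate of this ball, the gradient is $O(1/s)$. Hence $|Q(i\xi)|\lesssim1/s$ on the unit cubes in the ball that meet $X$. The Remez inequality [5] bounds the measure of this sublevel set by $Cs^{d-1/D}$. Thus (6.1) applies to the cubes meeting $X$, with $\alpha=d-1/D$.

We may assume that $\vartheta$ is small. Let $g$ be supported within distance $\vartheta$ of $\Pi_\vartheta$, and let $B$ be a ball of radius $1/\vartheta$. Slice $g$ along vertical translates of the paraboloid. Then (6.1) and the Cauchy–Schwarz inequality give

$$\|\hat g\|_{L^2(X\cap B)}\le C\vartheta^\gamma\|g\|,\qquad\gamma=\frac1{4dD}.$$

Cover $\mathbb R^d$ by such balls with bounded overlap. Choose functions $\psi_B$ with $|\psi_B|\ge1$ on $B$, inverse Fourier transforms supported in $B_\vartheta$, and $\sum_B|\psi_B|^2\lesssim1$. For $g$ supported in $\Pi_\vartheta$, apply the last estimate with $\psi_B\hat g$ in place of $\hat g$, and sum the squares. This gives $\|\hat g\|_{L^2(X)}\le C\vartheta^\gamma\|g\|$. The lemma is the dual statement. ∎

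### 6.2 Proof of Theorem 1.3

Constants may now depend on $\Omega$. Let $X_\eta$ be the set of $\xi$ for which $\eta+i\xi$ lies in an active cell. Put $D_j=\{\eta:2^j\le1+|\eta|<2^{j+1}\}$ and

$$I_j(f)^2=\int_{D_j}e^{-2h(\eta)}\det S_\eta\int_{X_\eta}|F(\eta+i\xi)|^2\,d\xi\,d\eta.$$

By (2.2) and (5.2), we need to show $\sum_jI_j(f)^2\lesssim\|f\|^2$. Let $f_k$ be the restriction of $f$ to the layer $2^{-k-1}<\operatorname{dist}(x,\partial\Omega)\le2^{-k}$. By Young's inequality for sequences, it suffices to prove

$$I_j(f_k)\lesssim2^{-c|j-k|}\|f_k\|,\qquad j,k\ge0.\tag{6.2}$$

Write $t=2^j$. The domain has inner and enclosing tangent balls of fixed radii. The enclosing balls and Lemma 2.1(i) give $\det S_\eta\lesssim t^{-(d+1)/2}$ on $D_j$. The inner balls give, for unit vectors $\theta$,

$$h(\theta)-\theta\cdot x\gtrsim\operatorname{dist}(x,\partial\Omega)+|\theta-\theta_x|^2,$$

where $\theta_x$ is the outer normal at a boundary point nearest to $x$. In polar coordinates we obtain

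$$\int_{D_j}e^{\eta\cdot x-h(\eta)}\det S_\eta\,d\eta\lesssim e^{-ct\operatorname{dist}(x,\partial\Omega)}.\tag{6.3}$$

With Plancherel's theorem, this proves (6.2) when $k-j$ is bounded above.

It remains to treat small $\tau=2^{j-k}$. Fix $\eta\in D_j$, $\eta\neq0$, and let $L$ be the part of the $k$th layer on which $h(\eta)-\eta\cdot x\le\tau^{-2/3}$. We claim that every $v$ with spectrum in $X_\eta$ satisfies

$$\|v\|_{L^2(L)}\lesssim\tau^c\|v\|_{L^2(\mathbb R^d)}.\tag{6.4}$$

By strong convexity, $L$ lies within $Ct^{-1/2}\tau^{-1/3}$ of the boundary point with normal $\eta/|\eta|$. Put $a=t^{-1/2}\tau^{1/3}$, and choose a maximal $ca$-separated set $\{x_l\}$ in this part of $\partial\Omega$.

Let $T_l$ be a linear map that scales the tangent directions at $x_l$ by factors comparable to $a$, and the inward normal by $a^2$. Choose it so that the second-order Taylor approximation of the boundary becomes $y_d=|y'|^2$. The boundary is $C^3$, and $(a^3+2^{-k})/a^2\lesssim\tau^{1/3}$. Therefore the sets $x_l+T_l\Pi_{C\tau^{1/3}}$ cover $L$.

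The set $T_lB_1$ has diameter $O(t^{-1/2})$. Its width in the direction of $\eta$ is

$$O(at^{-1/2}\tau^{-1/3}+a^2)=O(1/t).$$

The cap in (2.1) contains an ellipsoid with semiaxis comparable to $1/t$ in that direction and to $t^{-1/2}$ in the others. Hence $\|S_\eta^{-1}T_l\|\lesssim1$.

Let $\psi$ be a Schwartz function with compact spectrum and $|\psi|\ge1$ on $B_2$. Put $v_l(y)=\psi(y)v(x_l+T_ly)$. For $\xi\in X_\eta$ there is $\zeta'\in V$ with $|S_\eta(\eta+i\xi-\zeta')|\lesssim1$. It follows that $i$ times the spectrum of $v_l$ lies within bounded distance of $T_l^{\top}(V-\eta)$.

Since $V\ne\mathbb C^d$, this last set lies in an algebraic hypersurface of degree at most $nm$. So Lemma 6.1 applies to each $v_l$, with uniform constants. Separation of the $x_l$ gives $\sum_l|\psi(T_l^{-1}(x-x_l))|^2\lesssim1$. Summing over $l$ proves (6.4).

On the rest of the layer we have $e^{\eta\cdot x-h(\eta)}\le e^{-\tau^{-2/3}}$. Combining this with the dual of (6.4) gives

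$$e^{-2h(\eta)}\int_{X_\eta}\Big|\int f_ke^{(\eta+i\xi)\cdot x}dx\Big|^2d\xi\lesssim\tau^{2c}\int|f_k|^2e^{\eta\cdot x-h(\eta)}dx.$$

Now (6.3) yields (6.2), and the upper frame bound follows.

The series in Theorem 1.2(c) therefore converges in $L^2(\Omega)$ also for $\rho=0$. Thus $\mathrm H_0(\Omega)=\mathrm H(\Omega)$, and Theorem 1.2(d) supplies the lower bound. ∎

## 7 Examples

We end with a case in which plane waves suffice, and a case in which they cannot form a frame.

### 7.1 Bergman spaces

**Corollary 7.1.** *Let $\Omega\subset\mathbb C^k$ be a bounded convex domain. There is a sequence $\lambda_i\in\mathbb C^k$, with $O(T^k)$ terms of modulus at most $T$, such that every holomorphic $u\in L^2(\Omega)$ has a locally uniformly convergent expansion*

$$u(x)=\sum_iz_i\,\frac{e^{\lambda_i\cdot x}}{\|e^{\lambda_i\cdot x}\|_{L^2(\Omega)}},\qquad\|z\|\le C(k)\|u\|_{L^2(\Omega)}.$$

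*Under the boundary hypothesis of Theorem 1.3, these normalized exponentials form a frame for the Bergman space.*

*Proof.* For the Cauchy–Riemann system, in any real affine coordinates, each $\mathcal M_\nu$ is the ideal of an affine subspace $Y$ of dimension $k$. If $Y$ misses $B_R$, the quotient norm there is zero. Otherwise, composing $F$ with the orthogonal projection onto $Y$ gives

$$q_{\mathcal M_\nu}(F,B_R)\le\sup_{Y\cap B_{2R}}|F|.$$

By Cauchy's estimate, this supremum exceeds the maximum over a sufficiently fine net by at most $\vartheta\,q_{\mathcal M_\nu}(F,B_{3R})$. In §5.2 we may therefore take the $\mathcal M'$ to be the maximal ideals of the net points. The resulting functions are single exponentials with norms comparable to one. ∎

### 7.2 Plane waves on a cone

The continuous frame property proved for the disc and ball in [12, 21] has no $L^2$ analogue valid on all convex domains.

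**Proposition 7.2.** *Let $d\ge3$, let $\Omega$ be a truncated circular cone, and let $P(\partial)=\Delta+k^2$ with $k\ge0$. No positive measure $\mu$ on $V$ satisfies $\int|\langle u,e^{\zeta\cdot x}\rangle|^2d\mu(\zeta)\asymp\|u\|^2$ for all $u\in\mathrm H(\Omega)$.*

*Proof.* Let $K(x)=\sup|u(x)|^2/\|u\|^2$, over nonzero $u\in\mathrm H(\Omega)$. When $s=\operatorname{dist}(x,\partial\Omega)$ is small, $K(x)\asymp s^{-d}$. The upper bound is the interior estimate. For the lower bound, let $\theta$ be the outer normal at a nearest boundary point, and take

$$u(y)=\int_{\xi\perp\theta,\ 1\le s|\xi|\le2}e^{(i\xi+\sqrt{|\xi|^2-k^2}\,\theta)\cdot(y-x)}\,d\xi.$$

Then $u(x)\asymp s^{1-d}$, and Plancherel's theorem on the supporting half-space gives $\|u\|^2\lesssim s^{2-d}$.

Suppose that $\mu$ exists. Testing on reproducing kernels gives $\int e^{2\eta\cdot x}d\mu\asymp K(x)$. Hence the functions $v_x=e^{\eta\cdot x}\in L^2(\mu)$ satisfy $\langle v_x,v_y\rangle\asymp K((x+y)/2)$.

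Let $x_0$ be the vertex, and let $x_1,\dots,x_N$ be distinct boundary points at half height. Put $v_j=v_{(1-s)x_j}$. As $s\to0$, we have $\|v_j\|^2\asymp s^{-d}$ and $\langle v_0,v_j\rangle\asymp s^{-d}$, because the segments $[x_0,x_j]$ lie in the boundary. For distinct $j,l\ge1$, the midpoint of $x_j$ and $x_l$ is interior, so $\langle v_j,v_l\rangle$ stays bounded. The Cauchy–Schwarz inequality for $v_0$ and $\sum_{j\ge1}v_j$ gives $N^2\lesssim N$ in the limit. This is false for large $N$. ∎

This obstruction concerns rank one. Whether every bounded convex domain admits frames of exponential solutions of bounded rank remains open.
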